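\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fa}{\mathsf a}
\newcommand{\fb}{\mathsf b}
\newcommand{\fc}{\mathsf c}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title[Non-Laminar Steady Solutions near the Couette Flow]{Non-Laminar Steady Solutions of the Navier-Stokes Equations near the Couette Flow\\ with Vorticity, Navier, or No-Slip Boundary Conditions}
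\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Navier-Stokes equations, vorticity boundary condition, no-slip condition, plane Couette flow, exact coherent structures, subcritical transition, inviscid limit}
\subjclass[2020]{35Q30, 76D05, 76E30, 76F06}

\begin{abstract}
We study the unforced three-dimensional Navier-Stokes equations in a periodic channel, driven by a constant boundary vorticity or by two sliding walls with the Navier or no-slip condition. For every sufficiently small viscosity $\mu$, we construct at least $c/\mu$ smooth steady solutions other than the Couette flow. Thus the Couette flow is not globally stable. The solutions converge to it in $L^\infty\cap H^1$ as $\mu\downarrow0$, but their velocity gradients differ from the laminar one by order one. We first solve a long-wave system in which a wave and a row of streamwise vortices sustain each other. We then continue this solution to a nondegenerate solution of the full equations that is localized across the shear, and finally insert the walls. The proof uses no numerical computation.
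\end{abstract}
\maketitle

\section{Introduction}

A viscous incompressible fluid that is free of body forces obeys the Navier-Stokes equations:
\begin{equation}\label{NS}
\partial_tu+u\cdot\nabla u+\nabla p=\mu\Delta u,\qquad \nabla\cdot u=0.
\end{equation}
We consider them in the channel
$$
\Omega=(\R/\ell_1\Z)\times(-1,1)\times(\R/\ell_3\Z),
$$
with coordinates $(x,y,z)$, boundary $\Gamma=\{y=\pm1\}$, and outward normal $\nu$. The pressure is periodic as well, so the fluid is driven only through $\Gamma$. Let $u_C=ye_1$ be the Couette flow. For a slip length $\zeta\in[0,\infty]$, we impose
\begin{equation}\label{BC}
u^\bot|_\Gamma=0,\qquad \big((u-u_C)^\Vert+\zeta\,\partial_\nu(u-u_C)^\Vert\big)\big|_\Gamma=0,
\end{equation}
where $\bot$ and $\Vert$ indicate the normal and tangential parts. For $\zeta=0$ this is the no-slip condition on two sliding walls, and for $0<\zeta<\infty$ it is the Navier condition. For $\zeta=\infty$ it means $\partial_\nu(u-u_C)^\Vert=0$, which gives the kinematic and vorticity conditions with constant data:
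\begin{equation}\label{VBC}
u^\bot|_\Gamma=0,\qquad \omega^\Vert|_\Gamma=a:=-e_3,\qquad \omega=\nabla\times u.
\end{equation}
In each case $u_C$ is a steady solution for all $\mu$, and it also solves the Euler equations.

Chen-Osborne-Qian \cite{COQ} established local well-posedness under the kinematic and nonhomogeneous vorticity conditions, and the inviscid limit in $L^2$ on finite time intervals; see also \cite{MR,XX}. They identified the loss of the maximum principle for the vorticity as a main obstacle in three dimensions. Problem \eqref{NS}, \eqref{VBC} shows what is at stake. For planar flows, $\omega-a$ solves a drift-diffusion equation with zero boundary values. It therefore decays, and every steady solution is $u_C$ up to a constant velocity, however small $\mu$ is. For the rigidity of planar steady inviscid limits under other boundary conditions, see \cite{CWW,GXX}. This raises the question whether, in three dimensions, the same data can maintain forever a motion that is not laminar.

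For the no-slip condition this is a classical problem of hydrodynamic stability. The Couette flow attracts all solutions when $\mu$ is large (Joseph \cite{Jo}), and it is linearly stable for every $\mu$ (Romanov \cite{Ro}). Hence no steady solution bifurcates from it, although turbulence is observed when $\mu$ is small. Lower bounds for its basin of attraction are known; see Bedrossian-Germain-Masmoudi \cite{BGM} and, in the channel, Chen-Wei-Zhang \cite{CWZ}. In the opposite direction, there are steady Euler flows near $u_C$ (Lin-Zeng \cite{LZ}) and instability results for nearby flows (Li-Lin \cite{LL}, Li-Masmoudi-Zhao \cite{LMZ}). These do not exclude that every viscous solution eventually returns to $u_C$.

Non-laminar steady states were found numerically by Nagata \cite{Na} and Clever-Busse \cite{CB}. They are now called exact coherent structures, and they underlie the dynamical picture of transition to turbulence. They have been explained by the self-sustaining process of Waleffe \cite{Wa} and by the formal vortex-wave interaction theory of Hall-Smith \cite{HS} and Hall-Sherwin \cite{HSh}. Long-wave states were computed by Deguchi-Hall-Walton \cite{DHW}, and states localized at the viscous scale by Deguchi \cite{De} and Eckhardt-Zammert \cite{EZ}. As far as we know, the existence of a non-laminar steady state has not been proved for any value of $\mu$.

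\medskip
The main purpose of this paper is to prove it. We show in Theorem \ref{main} that, \emph{for all sufficiently small $\mu$ and all $\zeta\in[0,\infty]$, problem \eqref{NS}--\eqref{BC} has at least $c/\mu$ smooth steady solutions $u_\mu$, distinct up to translations, such that}
\begin{equation}\label{intro}
\|u_\mu-u_C\|_\infty\le C\mu^{1/2},\qquad \|\nabla(u_\mu-u_C)\|_2\le C\mu^{1/4},\qquad \|\partial_zu_\mu\|_\infty\ge c.
\end{equation}
In particular, no ball around $u_C$ in $L^\infty\cap H^1$ lies in its basin of attraction for all $\mu$. It was noted in \cite{COQ} that a strong inviscid limit up to the boundary requires the Euler flow to match the boundary vorticity. For steady solutions this is not sufficient: $u_C$ matches \eqref{VBC} exactly, but $u_\mu$ is unbounded in $H^2$. Our result concerns flat walls. It does not decide the finite-time inviscid limit problem under the no-slip condition \cite{Ka}.

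The solutions rest on two effects. A long irrotational wave makes the shear unstable to streamwise vortices, by a mechanism of Craik-Leibovich type \cite{Cr}. The vortices modify the shear slightly, and a weak modification of the right sign supports a long wave, as in \cite{LK,LZ}. The main observation is that one explicit quadratic form governs both effects, and that instability forces the right sign.

In Section 2, we rescale the equations, which introduces an aspect ratio $\e$ and a reduced viscosity $\kappa$. In Section 3, we estimate the linearized equations in weighted spaces. Fourier multipliers adapted to the shear are familiar from \cite{BGM}; ours distinguish the waves that will still be amplified from those that will not. In Section 4, we solve the system with $\e=0$ for small $\kappa$. In Section 5, we fix $\kappa$ and pass to $\e>0$. This is a singular perturbation, since the nonlinear terms lose derivatives as $\e\to0$. Finally, in Section 6, we fix $\e$ and impose the boundary conditions.

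\section{Rescaled Equations and Basic Identities}

Given $\delta,\e>0$, we seek a steady solution of \eqref{NS} of the form
\begin{equation}\label{scale}
ye_1+\delta\,(u_1,\e u_2,\e u_3)\Big(\frac{\e x}\delta,\frac y\delta,\frac z\delta\Big),\qquad \kappa:=\frac{\mu}{\e\delta^2},
\end{equation}
with $u$ of period $2\pi$ in its first and third arguments. From now on $(x,y,z)$ are the rescaled variables. Set
$$
\nabla_\e=(\e^2\partial_x,\partial_y,\partial_z),\qquad \Delta_\e=\nabla\cdot\nabla_\e,\qquad \cD=y\partial_x-\kappa\Delta_\e,\qquad \curl_\e u=\partial_yu_1-\e^2\partial_xu_2.
$$
Then \eqref{NS} becomes
\begin{equation}\label{lin}
\cD u+u_2e_1+\nabla_\e p=f,\qquad \nabla\cdot u=0,
\end{equation}
with $f=-u\cdot\nabla u$. Until Section 6, $y$ ranges over $\R$. We solve all nonlinear equations, and their linearizations, among real fields with the symmetries
\begin{equation}\label{sym}
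u(-x,-y,z)=(-u_1,-u_2,u_3)(x,y,z),\qquad u(x,y,-z)=(u_1,u_2,-u_3)(x,y,z).
\end{equation}
Auxiliary unknowns carry the induced symmetries, which all the maps below preserve.

A \emph{mode} $j=(m,n)\in\Z^2$ is a function $\varphi(y)e^{i(mx+nz)}$, and we write $\varphi(y)=\int\hat\varphi(\xi)e^{i\xi y}d\xi$. Let $\br\xi=1+|\xi|$ and $\|\varphi\|_{\cA^r}=\|\br\xi^r\hat\varphi\|_{L^1}$. The average in $z$ is denoted by a bar, the average in $x$ by $P_0$, and $P=1-P_0$.

\subsection{The linear system}
Let $j\ne0$ and $K=(\e^2m^2+n^2)^{1/2}$. On the mode $j$, the operator $\cD$ acts on $\hat\varphi$ as $-m\partial_\xi+\kappa(K^2+\xi^2)$. It has no tempered kernel, and $\varphi=\cD^{-1}\psi$ is given by
\begin{equation}\label{Dinv}
\hat\varphi(\xi)=\int_0^\infty E(t,\xi+mt)\hat\psi(\xi+mt)\,dt,\qquad E(t,\xi_0)=e^{-\kappa\int_0^t(K^2+(\xi_0-mt')^2)dt'}.
\end{equation}
If $K>0$, we eliminate the pressure by means of $q=-\Delta_\e u_2$ and $\eta=nu_1-\e^2mu_3$. System \eqref{lin} is equivalent to the Orr-Sommerfeld and Squire equations
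\begin{equation}\label{OS}
\cD q=K^2f_2+i\partial_y(mf_1+nf_3),\qquad \cD\eta=nf_1-\e^2mf_3-nu_2,
\end{equation}
together with
\begin{equation}\label{rec}
\hat u_2=\frac{\hat q}{K^2+\xi^2},\qquad K^2\hat u_1=n\hat\eta-\e^2m\xi\hat u_2,\qquad K^2\hat u_3=-m\hat\eta-n\xi\hat u_2.
\end{equation}
We denote the solution by $u=\cG f$. For $n\neq0$ this also makes sense when $\e=0$.

\subsection{Reduction to a fixed point problem}
Our unknown is $h=(f,F,\vartheta,\beta)$. Here $f$ is a vector field with $\bar f=0$, $F(x,y)$ is a scalar with $P_0F=0$, and $\vartheta,\beta$ are functions of $y$. Define
\begin{equation}\label{fields}
w=\cG f,\qquad \sigma=\cD^{-1}F,\qquad v=\e(\partial_y,-\partial_x,0)\Delta_\e^{-1}\sigma,\qquad V(y)=\e^{3/4}\int_0^y\beta,
\end{equation}
so that $\curl_\e v=\e\sigma$. Consider the system
\begin{equation}\label{Q}
\begin{aligned}
f&=-v\cdot\nabla w-w\cdot\nabla v-\sqrt\e\,(w\cdot\nabla w-\overline{w\cdot\nabla w})-V\partial_xw-w_2V'e_1,\\
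F&=-P\big(v\cdot\nabla\sigma+\curl_\e\overline{w\cdot\nabla w}\big)-V\partial_x\sigma-v_2\vartheta,\\
\vartheta&=\kappa^{-1}P_0\big(v_2\sigma+\partial_y\overline{w_1w_2}\big),\\
\beta&=\kappa^{-1}\e^{-3/4}P_0\big(v_1v_2+\e\,\overline{w_1w_2}\big).
\end{aligned}
\end{equation}
We write it as $h=\cQ_\e(h)$, where $\cQ_\e$ is a quadratic map.

If $h$ solves \eqref{Q}, then
\begin{equation}\label{total}
u=Ve_1+v+\sqrt\e\,w
\end{equation}
solves \eqref{lin} with right-hand side $-u\cdot\nabla u$. Indeed, the first equation gives the modes with $n\ne0$. Since $\partial_yP_0(v_1v_2)=\e P_0(v_2\sigma)$, the last two equations give $V''=\e\vartheta$. The second is therefore the vorticity equation for the modes $(m,0)$, $m\neq0$. The last equation reads $\kappa V'=P_0\overline{u_1u_2}$, which implies the mean momentum balance along $e_1$. The mean balance along $e_2$ determines the mean pressure, and the $z$-averaged balance along $e_3$ holds by \eqref{sym}.

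\section{Weighted Estimates for the Linearized Equations}

Let $0\le\e\le1$, $0<\kappa\le1$, and $j\neq0$. The constants in this section are absolute, except in Lemma \ref{smooth}. Fix $\alpha=5/4$, and set
$$
k=\max\{1,K\},\qquad \lambda=\max\{k,(|m|/\kappa)^{1/3}\},\qquad \xi_\pm=\max\{\pm\xi\sgn m,0\},
$$
$$
M_j(\xi)=\Big(1+\frac{\xi_+}k+\frac{|\xi|}\lambda\Big)^{\alpha},\qquad M_j^\flat(\xi)=\frac{M_j(\xi)}{k+|\xi|},\qquad \|\varphi\|_j=\|M_j\hat\varphi\|_{L^1}.
$$
A weight $W$ is \emph{admissible} if $W(\xi-mt)\le C(1+\kappa\lambda^2t)^CW(\xi)$ for $t\ge0$. Products and positive powers of admissible weights are admissible. Since $|m|\le\kappa\lambda^3$, the weights $M_j$ and $\br{\xi/\lambda}^{-1}$ are admissible. So is $M_j^{1/\alpha}/(k+|\xi|)$, which is comparable to $1/(k+\min\{\xi_-,\lambda\})$, and hence so is $M_j^\flat$. These expressions also show that
\begin{equation}\label{peetre}
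\|W\widehat{\psi\varphi}\|_{L^1}\le C\|\psi\|_{\cA^\alpha}\|W\hat\varphi\|_{L^1}\qquad\text{for } W=M_j,\ M_j^\flat.
\end{equation}

\begin{lemma}\label{scalar}
Let $\varphi=\cD^{-1}\psi$ be a mode $j\neq0$, and let $W$ be admissible. Then
\begin{gather}
\kappa\|(\lambda^2+\xi^2)W\hat\varphi\|_{L^1}+|m|\,\|W\partial_\xi\hat\varphi\|_{L^1}+|m|\,\|W\hat\varphi\|_{L^\infty}\le C\|W\hat\psi\|_{L^1},\label{s1}\\
(|m|+\kappa k^3)\,\|(k+|\xi|)^{-2}M_j\hat\varphi\|_{L^1}\le C\|M_j^\flat\hat\psi\|_{L^1}.\label{s2}
\end{gather}
\end{lemma}

\begin{proof}
Write $\xi(t)=\xi_0-mt$. We have
$$
E(t,\xi_0)\le e^{-\kappa K^2t-\kappa m^2t^3/12}\le Ce^{-c\kappa\lambda^2t},
$$
and hence $E^{1/2}W(\xi(t))\le CW(\xi_0)$. Also $\int_0^\infty\kappa(\lambda^2+\xi(t)^2)E^{1/2}dt\le C$, because $\kappa\xi(t)^2E^{1/2}\le-2\partial_tE^{1/2}$. Formula \eqref{Dinv} now bounds the first and third terms of \eqref{s1}. The equation bounds the second.

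The part of \eqref{s2} with $\kappa k^3$ follows from \eqref{s1}. For the other part we need
$$
|m|\int_0^\infty E(t,\xi_0)\frac{M_j(\xi(t))}{(k+|\xi(t)|)^2}\,dt\le CM_j^\flat(\xi_0).
$$
While $m\xi(t)>0$, the weight $M_j$ is comparable to $(1+|\xi|/k)^\alpha$. This portion of the integral has the required bound because $\alpha>1$. The remaining portion starts at $\xi_1=0$ or at $\xi_1=\xi_0$. There $EM_j\le CM_j(\xi_1)$, so it contributes at most $CM_j^\flat(\xi_1)\le CM_j^\flat(\xi_0)$.
\end{proof}

For vector fields we use the norm
$$
|f|_j=\|f_1\|_j+\gamma\|f_2\|_j+\gamma\|f_3\|_j,\qquad \gamma=\e+\frac{k}{|m|+\kappa k^3}.
$$
Note that
\begin{equation}\label{gamma}
\gamma|m|\le2k,\qquad \frac1{\gamma\kappa\lambda^2}\le\frac{2\lambda}k,\qquad \frac{\sqrt\e\,|m|}{\kappa\lambda^2}\le\kappa^{-1/2}.
\end{equation}
The last inequality follows from $\lambda^4\ge K|m|/\kappa\geq\e m^2/\kappa$.

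\begin{lemma}\label{vector}
If $K\ge1$ and $u=\cG f$, then $\kappa|(\lambda^2-\partial_y^2)u|_j+|y\partial_xu|_j\le C|f|_j$.
\end{lemma}

\begin{proof}
By \eqref{OS} and \eqref{gamma}, $\|M_j^\flat\widehat{\cD q}\|_{L^1}\le2K\gamma^{-1}|f|_j$. Then \eqref{s2} gives $\|u_2\|_j\le C|f|_j$, and hence $\|\cD\eta\|_j\le CK|f|_j$. By \eqref{rec},
$$
|\hat u_1|+\gamma|\hat u_2|+\gamma|\hat u_3|\le\frac CK\Big(|\hat\eta|+\frac{\gamma|\hat q|}{K+|\xi|}\Big).
$$
The same inequality holds with $m\partial_\xi$ applied to $\hat u,\hat\eta,\hat q$, if we add $C|\hat u_2|$ on the right. It remains to apply \eqref{s1} to $\eta$ and $q$.
\end{proof}

\begin{lemma}\label{smooth}
Fix $\e,\kappa>0$, $r\in\R$, and $l\in\{1,2\}$. Then, uniformly in $j\neq0$,
$$
\|(|j|+|\xi|)^{r+3/2}\widehat{\cG f}\|_{L^l}\le C\|(|j|+|\xi|)^r\hat f\|_{L^l}.
$$
\end{lemma}

\begin{proof}
We have $E(t,\xi+mt)\le e^{-\kappa t(K^2+\xi^2)/4}\le Ct^{-3/4}e^{-ct}(|j|+|\xi|)^{-3/2}$. The shift by $mt$ changes $|j|+|\xi|$ by a factor at most $1+t$. Minkowski's inequality gives the estimate for $\cD^{-1}$, and \eqref{OS}--\eqref{rec} transfer it to $\cG$.
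\end{proof}

\section{The Long-Wave System}

On the mode $(m,0)$,
\begin{equation}\label{poisson}
\hat v_2=\frac{i\e m}{\e^2m^2+\xi^2}\,\hat\sigma,\qquad m\hat v_1=-\xi\hat v_2.
\end{equation}
The first multiplier concentrates at $\xi=0$ as $\e\to0$. We therefore define $\cQ_0$ by replacing $v$ with $g(x)e_2$, where $g$ has the Fourier coefficients
$$
g_m=i\pi\sgn(m)\,\hat\sigma_m(0).
$$
More precisely, $h=\cQ_0(h)$ means that $\beta=0$ and, with $\e=0$ in $\cG$ and $\cD$,
\begin{equation}\label{Q0}
\begin{gathered}
f=-g\partial_yw-g'w_1e_2,\qquad F=-P\big(g\partial_y\sigma+\partial_y\overline{w\cdot\nabla w_1}\big)-g\vartheta,\\
\vartheta=\kappa^{-1}P_0\big(g\sigma+\partial_y\overline{w_1w_2}\big).
\end{gathered}
\end{equation}
Set $\Lambda=\kappa^{-1/3}$ and $R=\Lambda^{1/3}$. We say that $h$ is \emph{of class $s$} if $\vartheta,\beta\in\cA^2$ and
$$
\sum_{n\neq0}R^{|m|}\br j^s\|f_j\|_{\cA^\alpha}+\sum_{m\ne0}R^{|m|}|m|^s\|F_m\|_{\cA^{\alpha-1}}<\infty.
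$$
The goal of this section is the following result.

\begin{proposition}\label{long}
Let $s\ge16$. For all sufficiently small $\kappa$, there is a solution $h^*=\cQ_0(h^*)$ of class $s$ such that

{\rm (i)} The mode $(1,0)$ of $\sigma^*$ and the mode $(0,1)$ of $w_1^*$ are nonzero;

{\rm (ii)} The modes of $w_1^*$ at $y=0$ satisfy $\sum_jR^{|m|}|w^*_{1,j}(0)|\le C_s\kappa^{5/9}$;

{\rm (iii)} The equation $h=D\cQ_0(h^*)h$ has no nonzero solution of class $16$.
\end{proposition}

\subsection{Reduction to the streak and the wave}
Let $A=1-\partial_y^2$ and $B=1+\partial_y^2$. We take
$$
w=\sqrt2\,\big(U\cos z,\ Q\cos z,\ -(U_x+Q_y)\sin z\big),
$$
with $U,Q$ depending on $(x,y)$. By \eqref{OS}, the first equation of \eqref{Q0} is equivalent to
\begin{equation}\label{UQ}
(y\partial_x+g\partial_y+\kappa A)U=-Q,\qquad (y\partial_x+g\partial_y+\kappa A)AQ=-g'BU.
\end{equation}
The other two equations simplify in terms of
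$$
\rho=\tfrac12\partial_y^2(U^2)-\sigma-\int_0^y\vartheta,\qquad e=U_y^2+U^2.
$$
This choice is suggested by the area coordinates for a diffusing scalar \cite{Nak}. With $L=y\partial_x+g\partial_y-\kappa\partial_y^2$, we have
$$
\overline{w\cdot\nabla w_1}=(U^2)_x+(UQ)_y,\qquad L(\tfrac12U^2)=-UQ-\kappa e,\qquad L\partial_y^2=\partial_y^2L-2\partial_x\partial_y.
$$
Given \eqref{UQ}, the equations for $F$ and $\vartheta$ are therefore equivalent to
\begin{equation}\label{rho}
PL\rho=-\kappa P e_{yy},\qquad \kappa P_0\rho_y=\kappa P_0e_y+P_0(g\rho).
\end{equation}
Now put
$$
g=\kappa G,\qquad P_0U=\theta(y),\qquad PU=\kappa\fa,\qquad PAQ=\kappa\fb,\qquad P\rho=\kappa\fc,
$$
and $J=P_0(G\fb_y+G'B\fa)$. The average of the second equation of \eqref{UQ} gives $P_0Q=-\kappa A^{-2}J$. The modes with $m\neq0$ satisfy
\begin{equation}\label{abc}
\begin{aligned}
\cD\fb&=-G'B\theta-\kappa P(G\fb_y+G'B\fa)+\kappa GA^{-1}J',\\
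\cD\fa&=-A^{-1}\fb-G\theta'-\kappa P(G\fa_y),\\
\cD\fc&=-GP_0e_y-Pe_{yy}-\kappa P(G\fc_y)-\kappa GP_0(G\fc).
\end{aligned}
\end{equation}
Here $K=1$ in the first two equations and $K=0$ in the third. The remaining equations are
\begin{equation}\label{N}
\theta=A^{-3}J-\kappa A^{-1}P_0(G\fa_y),\qquad G_m=-i\pi\sgn(m)\,\hat\fc_m(0).
\end{equation}
Once \eqref{abc} is solved, \eqref{N} takes the form $(\theta,G)=\cN_\kappa(\theta,G)$. By \eqref{sym}, $\theta$ and $G$ are odd.

\subsection{An eigenvalue problem}
Identify an odd $\theta\in\cA^{\alpha+1}$ with the function $\phi$ in $\theta(y)=\int_0^\infty\phi(\xi)\sin(\xi y)\,d\xi$. For $\xi\geq0$, define
$$
S(\xi)=\int_\xi^\infty(1-t^2)\phi(t)\,dt,\qquad T(\xi)=\int_0^\xi\Big(t\phi(t)-\frac{S(t)}{1+t^2}\Big)dt,\qquad \cK\phi=\frac{\xi S+(1-\xi^2)T}{(1+\xi^2)^3}.
$$
We extend $S$ evenly and $T$ oddly. With $e_0=(\theta')^2+\theta^2$, set
$$
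I(\theta)=-\pi\int_0^\infty\xi\,\hat e_0(\xi)\,d\xi.
$$
The operator $\cK$ will describe the action of the wave on the streak $\theta$, and the number $I$ the action of the streak on the wave.

\begin{lemma}\label{eigen}
The operator $\cK$ is compact from $\cA^{\alpha+1}$ to $Z=L^2(\R_+,(1+\xi^2)^3d\xi)\subset\cA^{\alpha+1}$, and it is self-adjoint on $Z$. Its largest eigenvalue $\tau$ is positive and simple. A corresponding real eigenfunction $\theta_*$ satisfies $I(\theta_*)>0$.
\end{lemma}

\begin{proof}
The sup norms and total variations of $S$ and $T$ are at most $C\|\theta\|_{\cA^2}$. Thus $|\cK\phi|\le C\br\xi^{-4}\|\theta\|_{\cA^2}$, and compactness follows from Helly's theorem and dominated convergence. The inclusion $Z\subset\cA^{\alpha+1}$ holds because $\alpha<3/2$. An integration by parts gives the symmetric expression
\begin{equation}\label{form}
(\cK\phi,\tilde\phi)_Z=\int_0^\infty\Big(\xi S\tilde\phi+\xi\phi\tilde S-\frac{S\tilde S}{1+\xi^2}\Big)d\xi.
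\end{equation}
Choose a nonzero real $S\in C_c^\infty(1,\infty)$ and $\phi=-S'/(1-\xi^2)$. Then
$$
(\cK\phi,\phi)_Z=\int_0^\infty\Big(\frac{1+\xi^2}{(1-\xi^2)^2}-\frac1{1+\xi^2}\Big)S^2\,d\xi>0,
$$
so $\tau>0$. If $\cK\phi=\tau\phi$, then $(S,T)$ solves a linear first-order system with smooth coefficients and $T(0)=0$. It is determined by $S(0)$, so $\tau$ is simple.

For $\phi\in Z$ we have $e_0'=2\theta'B\theta$ and $B\theta=y\int_0^\infty S\cos(\xi y)\,d\xi$. Hence $e_0'/y\in L^1$, and Plancherel's theorem gives
$$
I(\theta)=\frac12\int_\R\frac{e_0'}y\,dy=\pi\int_0^\infty\xi\phi S\,d\xi.
$$
Comparing with \eqref{form}, we obtain the key identity
$$
\frac2\pi I(\theta)=(\cK\phi,\phi)_Z+\int_0^\infty\frac{S^2}{1+\xi^2}\,d\xi.
$$
Its right-hand side is positive for $\theta=\theta_*$.
\end{proof}

\subsection{Main estimate}
For $s\ge6$, let $\varpi_m=R^{|m|-1}|m|^s$. Let $Y_s$ be the space of odd pairs $(\theta,G)$ with the norm $\|\theta\|_{\cA^{\alpha+1}}+\sum_{m\neq0}\varpi_m|G_m|$. In \eqref{abc} we have $k=1$ and $\lambda=\Lambda|m|^{1/3}$, so that $M_j=M_m$ depends only on $m$. We use the admissible weights
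$$
W^\fa_m=M_m,\qquad W^\fb_m=\frac{M_m}{|m|\br\xi},\qquad W^\fc_m=\frac{M_m}{|m|\br\xi^\alpha\br{\xi/\lambda}^{2-\alpha}}.
$$
For $\varphi=\fa,\fb,\fc$, set $\|\varphi\|=\sum_{m\ne0}\varpi_m\|W^\varphi_m\widehat{(\cD\varphi)}_m\|_{L^1}$.

\begin{lemma}\label{limit}
Fix $s\geq6$ and a radius. For small $\kappa$ and $(\theta,G)$ in the ball of that radius in the complexification of $Y_s$, system \eqref{abc} has a unique solution of finite norms, and $\|\fa\|+\|\fb\|+\|\fc\|\le C$. The map $\cN_\kappa$ is analytic on the ball, and $\|\cN_\kappa-\cN_0\|_{Y_s}\to0$ uniformly there as $\kappa\to0$, where
$$
\cN_0(\theta,G)=\Big(P_0(G^2)\,\cK\theta,\ \big(I(\theta)\,G_m/|m|\big)_{m\neq0}\Big).
$$
\end{lemma}

\begin{proof}
The constants here do not depend on $\kappa$.

\medskip
\emph{Step 1. Comparison of the weights.} For a fixed sign of $m$, each of the three weights $W_m$ is nonincreasing in $|m|$, while $m^2W_m$ is nondecreasing. Also $W_{-m}\le C|m|\Lambda^\alpha W_m$. Hence
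\begin{equation}\label{w1}
W_m\le C|m''|^3\Lambda^\alpha W_{m''}\qquad\text{for all } m,m''\ne0.
\end{equation}
Suppose that $m=m'+m''$, all three nonzero, and let $\underline m=\min\{|m'|,|m''|\}$. Then $|m'|,|m''|\le2\underline m|m|$, and
\begin{equation}\label{w2}
W_m\le C\underline m^3W_{m''}\ \text{ if }mm''>0,\qquad W_m\le C\underline m^3\Lambda^\alpha W_{m''}\ \text{ if }mm''<0.
\end{equation}
The second case can occur only if $m'm''<0$. On the other hand,
\begin{equation}\label{w3}
\underline m^s\varpi_m\le2^sR^{\,\sgn(m'm'')}\varpi_{m'}\varpi_{m''}.
\end{equation}
Thus, in a product, passing from the weights of the factors to that of the product costs at most
$$
C\Theta,\qquad \Theta:=R+\Lambda^\alpha/R\le2\Lambda^{11/12}.
$$

\medskip
\emph{Step 2. The equations for $\fa$ and $\fb$.} By \eqref{s1},
\begin{equation}\label{gain}
\kappa\|\br\xi^rW\hat\varphi_m\|_{L^1}\le C\Lambda^{r-2}\|W\widehat{(\cD\varphi)}_m\|_{L^1},\qquad 0\le r\le2.
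\end{equation}
We measure each term of \eqref{abc} with the weight of its equation. By Step 1 and \eqref{gain}, the terms $\kappa P(G\varphi_y)$ have norm at most $C\Theta\Lambda^{-1}\|\varphi\|$. Since $|m'|\br\xi^2W_m^\fb\le2\underline m\br\xi W^\fa_m$, the term $\kappa P(G'B\fa)$ has norm at most $C\Theta\Lambda^{-1}\|\fa\|$. Next,
$$
|\widehat{A^{-1}J'}|\le C\sum_{m}|G_{-m}|\big(|\hat\fb_m|+|m|\br\xi|\hat\fa_m|\big).
$$
So \eqref{w1} and \eqref{gain} bound $\kappa GA^{-1}J'$ by $C\Lambda^{\alpha-2}(\|\fa\|+\|\fb\|)$. All these factors tend to zero.

The sources $G'B\theta$ and $G\theta'$ are bounded because $M_m\le C\br\xi^\alpha$. By \eqref{s2}, $A^{-1}\fb$ has norm at most $C\|\fb\|$. The system is thus a small perturbation of a triangular one. A Neumann series gives a unique solution, linear in $\theta$, which differs by $o(1)$ from the solution of
$$
\cD\fb^0=-G'B\theta,\qquad \cD\fa^0=-A^{-1}\fb^0-G\theta'.
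$$

\medskip
\emph{Step 3. The equation for $\fc$.} As in Step 2, its last two terms have norm $o(1)\|\fc\|$. Expand
$$
e=e_0+2\kappa(\theta'\fa_y+\theta\fa)+\kappa^2(\fa_y^2+\fa^2),
$$
and note that $W_m^\fc\le C$ and $\xi^2W^\fc_m\le\Lambda^{2-\alpha}M_m$. By \eqref{peetre} and \eqref{gain}, the part of $Pe_{yy}$ linear in $\fa$ has norm $O(\Lambda^{2-\alpha}\Lambda^{-1})=o(1)$.

For the quadratic part we use $M_m(\xi'+\xi'')\le M_m(\xi')M_m(\xi'')$ and apply \eqref{w2} to both factors. At most one of $m',m''$ differs in sign from $m$. Since $s\geq6$, this part has norm $O(\Lambda^{2-\alpha}\Theta\Lambda^{-2})=o(1)$.

Finally, \eqref{gain} gives $\|P_0e_y-e_0'\|_{\cA^0}\le C\Lambda^{-1}$. Hence $\fc$ is uniquely determined, and $\|\fc-\fc^0\|=o(1)$, where $\cD\fc^0=-Ge_0'$. The Neumann series also give analyticity.

\medskip
\emph{Step 4. The limit.} The $L^\infty$ bound in \eqref{s1} gives
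$$
\sum_m\varpi_m\Big(\|m\hat\fa_m\|_{L^\infty}+\|\br\xi^{-1}\hat\fb_m\|_{L^\infty}+|\hat\fc_m(0)|\Big)\le C(\|\fa\|+\|\fb\|+\|\fc\|).
$$
In particular $|\widehat{A^{-3}J}|\le C\br\xi^{-4}(\|\fa\|+\|\fb\|)$, and $\br\xi^{\alpha+1-4}$ is integrable. By \eqref{gain}, $\kappa A^{-1}P_0(G\fa_y)=O(\Lambda^{\alpha-2})$ in $\cA^{\alpha+1}$. Up to an error $o(1)$ in $Y_s$, we may therefore drop this term and use $\fa^0,\fb^0,\fc^0$ in \eqref{N}.

In \eqref{Dinv}, the damping factor between the frequencies $\xi'$ and $\xi$ equals
$$
\exp\Big(-\frac\kappa{|m|}\Big|\int_\xi^{\xi'}(K^2+t^2)\,dt\Big|\Big).
$$
It tends to $1$ locally uniformly, and uniformly in $m$. The functions $B\theta$, $\theta'$, and $e_0'$ are bounded in $\cA^{\alpha-1}$, so their Fourier transforms have uniformly small tails. Consequently,
$$
\hat\fb^0_m=-\tfrac12G_m\big(S+o(1)\big),\qquad m\hat\fa^0_m=\tfrac12G_m\big(T-\sgn(m)T(\infty)+o(1)\big),
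$$
$$
\hat\fc^0_m(0)=-\frac{iG_m}m\Big(\int_0^\infty\xi\hat e_0\,d\xi+o(1)\Big).
$$
The errors are bounded and tend to zero locally uniformly in $\xi$, uniformly in $m$ and $\theta$. In
$$
\hat J=\sum_mG_{-m}\big(i\xi\hat\fb_m-im(1-\xi^2)\hat\fa_m\big),
$$
the terms with $T(\infty)$ cancel between $m$ and $-m$. The limit is $\frac1{2i}P_0(G^2)(\xi S+(1-\xi^2)T)$. Since $\hat\theta=\phi/(2i)$ for $\xi>0$, the lemma follows.
\end{proof}

\subsection{Existence and nondegeneracy}

\begin{proof}[Proof of Proposition \ref{long}]
\emph{Step 1. Existence.} By Lemma \ref{eigen}, we can normalize $\theta_*$ so that $I(\theta_*)=1$. Let $G_*=\sqrt{2/\tau}\,\sin x$. Then $(\theta_*,G_*)$ is a fixed point of $\cN_0$.

The operator $1-D\cN_0(\theta_*,G_*)$ multiplies the coefficients $G_m$ with $|m|\ge2$ by $1-1/|m|$. On the remaining variables it is a compact perturbation of the identity. If $(\dot\theta,tG_*)$ is in its kernel, then
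$$
(1-\cK/\tau)\dot\theta=2t\theta_*,\qquad DI(\theta_*)\dot\theta=0.
$$
Pairing the first equation with $\theta_*$ in $Z$ gives $t=0$. Then $\dot\theta$ is a multiple of $\theta_*$, and the second equation gives $\dot\theta=0$. Hence this operator is invertible, uniformly in $R$.

By Lemma \ref{limit} and Cauchy's estimates, $\cN_\kappa-\cN_0\to0$ in $C^1$ on bounded sets. So $\cN_\kappa$ has a real fixed point $(\theta,G)$ at distance $o(1)$ from $(\theta_*,G_*)$ in $Y_{s+10}$, and $1-D\cN_\kappa(\theta,G)$ is invertible on $Y_6$. This gives (i). Since $\theta(0)=0$, we have $w_1|_{y=0}=\sqrt2\,\kappa\fa(x,0)\cos z$. By \eqref{gain}, the sum in (ii) is at most $CR\Lambda^{-2}=C\kappa^{5/9}$.

We check the regularity mode by mode. The bounds on $\theta,\fa,\fb$ give $w\in\cA^{\alpha+1}$, hence $f\in\cA^\alpha$ and $w\in\cA^{\alpha+2}$. The bound on $\fc$ and \eqref{rho} give $\sigma\in\cA^\alpha$ and $\vartheta\in\cA^{\alpha-1}$. Then \eqref{Q0} gives $F\in\cA^{\alpha-1}$, $\sigma\in\cA^{\alpha+1}$, and $\vartheta\in\cA^2$. These steps lose fewer than ten powers of $|m|$, so the solution is of class $s$.

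\medskip
\emph{Step 2. Nondegeneracy.} Let $h=D\cQ_0(h^*)h$ be of class $16$. The corresponding variations of $\theta,G,\fa,\fb,\fc$ have finite norms with $s=6$, as one reads off from their equations. The modes with $|n|\le1$ form a closed system, which is the linearization of \eqref{abc}--\eqref{N}. They vanish by Step 1.

For $n\ge2$, write the corresponding part of $(w_1,w_2)$ as $(U,Q/n)(x,ny)\cos nz$. Then $(U,Q)$ solves \eqref{UQ} with $(\kappa,G)$ replaced by $(n^3\kappa,G/n)$. Let $\|\varphi\|_*=\sum_m\|\hat\varphi_m\|_{L^1}$. For every $\kappa'>0$, \eqref{Dinv} gives $\kappa'\|A\varphi\|_*\le\|(y\partial_x+\kappa'A)\varphi\|_*$. Therefore
$$
\|AU\|_*\le\frac{\|Q\|_*}{n^3\kappa}+\frac Cn\|AU\|_*,\qquad \|A^2Q\|_*\le\frac Cn\big(\|A^2Q\|_*+\|AU\|_*\big).
$$
So $U=Q=0$ if $n^4\kappa\ge C_1$, for a suitable constant $C_1$.

Otherwise $n^3\kappa\le C\kappa^{1/4}$, and Lemma \ref{limit} applies with $n^3\kappa$ in place of $\kappa$; this only decreases $R$. The average $\dot\theta=P_0U$ then satisfies
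$$
\big\|\dot\theta-(n^2\tau)^{-1}\cK\dot\theta\big\|_{\cA^{\alpha+1}}\le o(1)\|\dot\theta\|_{\cA^{\alpha+1}},
$$
uniformly in these $n$. Since $\tau$ is the largest eigenvalue, $1-t\cK$ is uniformly invertible for $0\le t\le1/(4\tau)$. Thus $\dot\theta=0$, and then $U=Q=0$.
\end{proof}

\section{Construction of Localized Solutions}

We now solve \eqref{Q} for small $\e>0$. In this section $C$ may depend on $\kappa$, while $C_0$ and $N$ denote absolute constants. The mode $j$ of $h$ is measured by
$$
[h]_j=\begin{cases}|f_j|_j,&n\ne0,\\ \varrho_m\|M_j^\flat\hat F_m\|_{L^1},&n=0\neq m,\\ \|\vartheta\|_{\cA^2}+\|\beta\|_{\cA^2},&j=0,\end{cases}\qquad \varrho_m=\sqrt\e+|m|^{-1/2}.
$$
Uniformly in $\e$, the ratio of $[h]_j$ to the norm of the same mode in $\cA^\alpha$, $\cA^{\alpha-1}$, or $\cA^2$, respectively, lies between $c\br j^{-N}$ and $C$. Let $X_\e$ be the space with the norm $\sum_jR^{|m|}\br j^s[h]_j$, where $s$ is fixed below.

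If $h$ has the single mode $j$ and $[h]_j=1$, then Lemmas \ref{scalar}--\ref{vector} and \eqref{poisson} give
\begin{equation}\label{crude}
\begin{aligned}
&\|(w,\,v_2,\,\e^{-11/12}v_1)\|_{\cA^{\alpha+2}}+\|\sigma\|_{\cA^{\alpha+1}}+\|y\partial_xw\|_{\cA^\alpha}\\
&\qquad+\|y\partial_x\sigma\|_{\cA^{\alpha-1}}+\e^{-3/4}\|(V',V/y)\|_{\cA^2}\le C\br j^N.
\end{aligned}
\end{equation}
For $v$ we have used the bound on $\|\hat\sigma\|_{L^\infty}$ in the range $|\xi|\le1$, and $\e\log(2/\e)\le C\e^{11/12}$. For $V/y$ we have used
\begin{equation}\label{hardy}
\Big\|\frac{\psi-\psi(0)}y\Big\|_{\cA^r}=\Big\|\int_0^1\psi'(ty)\,dt\Big\|_{\cA^r}\le\|\psi'\|_{\cA^r},\qquad r\geq0.
\end{equation}

If in addition $K\ge1$, then the velocity \eqref{total} of $h$ has the form $\sqrt\e\,\tilde w$, with $\tilde w=\cG\tilde f$ and $|\tilde f|_j\le C_0$. Indeed, $\tilde f=f$ for $n\ne0$. For $n=0$ we take $\tilde f=\sqrt\e(\partial_y,-\partial_x,0)\Delta_\e^{-1}F$ and note that $\gamma\le2\e$. By Lemma \ref{vector} and \eqref{gamma},
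\begin{equation}\label{marginal}
\sqrt\e\,|\partial_x\tilde w|_j\le\frac{C_0\sqrt\e\,|m|}{\kappa\lambda^2}\le C_0\kappa^{-1/2}.
\end{equation}
This quantity does not tend to zero with $\e$ uniformly in $j$. Proposition \ref{long}(ii) will compensate for it.

\subsection{Bilinear estimate}

\begin{lemma}\label{bilinear}
Let $h$ and $h^\circ$ have the single modes $j$ and $j^\circ$, with $[h]_j=[h^\circ]_{j^\circ}=1$. Then
$$
[D\cQ_\e(h^\circ)h]_{j+j^\circ}\le C\br{j^\circ}^N\big(\e^{1/6}+\br j^{-1/6}\big)+\Sigma.
$$
Here $\Sigma=\sqrt\e\,\big|w_1^\circ|_{y=0}\,\partial_x\tilde w\big|_{j+j^\circ}$ if $|j|>2|j^\circ|$, $K\ge1$, and $n^\circ\ne0$, and $\Sigma=0$ otherwise. Moreover, $\Sigma\le C\br{j^\circ}^N$.
\end{lemma}

\begin{proof}
We write $\lesssim$ for an inequality up to a factor $C\br{j^\circ}^N$, increasing $N$ finitely many times. If $|j|\le2|j^\circ|$, the claim follows from \eqref{crude} and the algebra property of $\cA^r$. So let $|j|>2|j^\circ|$.

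Passing from $j$ to $j+j^\circ$ changes $k,\lambda,\gamma,\varrho_m$, and the weights by factors $\lesssim1$. For the weights, note that if $\sgn m$ changes, then $|m|\le|m^\circ|$ and hence $\lambda/k\lesssim1$. In particular $\Sigma\lesssim1$, by \eqref{marginal}. We shall use \eqref{peetre}, together with
$$
\lambda\ge c\br j^{1/3},\qquad \lambda/k\le C\min\{\e^{-1/3},\br m^{1/3}\},\qquad |m|/\lambda^2\le C\min\{\e^{-1/2},|m|^{1/3}\}.
$$

\medskip
\emph{Step 1. The case $K\ge1$, unless $n=n^\circ=0$.} Let $b$ be a vector field of mode $j^\circ$, and let $\mathcal B=b\cdot\nabla\tilde w+\tilde w\cdot\nabla b$. Lemma \ref{vector} gives
\begin{equation}\label{B}
\big|\mathcal B-b_1|_{y=0}\,\partial_x\tilde w\big|_{j+j^\circ}\lesssim\frac\lambda k\|b_1\|_{\cA^{\alpha+1}}+\frac1\lambda\|b\|_{\cA^{\alpha+1}}.
\end{equation}
To see this, bound $(b_1-b_1|_{y=0})\partial_x\tilde w$ by \eqref{hardy} and the estimate for $y\partial_x\tilde w$. The terms $b_2\partial_y\tilde w$ and $b_3\partial_z\tilde w$ carry the factor $\lambda^{-1}$. The terms $\tilde w_2\partial_yb_1$ and $\tilde w_3\partial_zb_1$ carry $(\gamma\lambda^2)^{-1}\le C\lambda/k$. All other terms carry $\lambda^{-2}$, since $\gamma\le C$.

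Let $n^\circ\ne0$ and take $b=w^\circ$. If $n+n^\circ\ne0$, the output is $f=-\sqrt\e\,\mathcal B$, and \eqref{B} proves the claim. If $n+n^\circ=0$, the output is $F=-\curl_\e\mathcal B$, of norm at most $\varrho_{m+m^\circ}|\mathcal B|_{j+j^\circ}$. The summand $\sqrt\e$ of $\varrho_{m+m^\circ}$ is treated as before. The other summand is at most $C\br j^{-1/2}$, while $|\mathcal B|_{j+j^\circ}\lesssim\br j^{1/3}$.

If $n^\circ=0\ne m^\circ$, the output is $f=-\mathcal B$ with $b=v^\circ$. Its norm is $\lesssim\e^{11/12-1/2}+\lambda^{-1}$. If $j^\circ=0$, the output is $-(V^\circ/y)\,y\partial_xw-w_2(V^\circ)'e_1$, of norm $\lesssim\e^{3/4}\lambda/k$.

\medskip
\emph{Step 2. Bounds for a planar mode.} Let $n=0$. We claim that
\begin{equation}\label{v2}
\|(k+|\xi|)M_j\hat v_2\|_{L^1}\le\frac{Ck}{\varrho_m\lambda^2}.
\end{equation}
Where $\max\{K,|\xi|\}\ge1$, \eqref{poisson} bounds the integrand by $CkM_j^\flat|\hat\sigma|$, and \eqref{s1} applies. If $K<1$, the integral over $|\xi|\le1$ is at most $C\|\hat\sigma\|_{L^\infty(-1,1)}\le C/(\varrho_m|m|)$, and $|m|\ge c\lambda^2$. This proves \eqref{v2}. Since $m\hat v_1=-\xi\hat v_2$ and $k\le|m|$, it follows that $\varrho_m\|v\|_j\le C\lambda^{-2}$.

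If $K<1$, we also have $\gamma|m|\le2$, $\e\lambda\le C$, and $\|\partial_yv_1\|_j\le\e\|\sigma\|_j$. Hence
$$
\|v\|_j+\|\partial_yv\|_j+|\partial_xv|_j\le C\varrho_m^{-1}\lambda^{-2}\le C|m|^{-1/6}.
$$
This bounds $v\cdot\nabla w^\circ+w^\circ\cdot\nabla v$ and settles the case $K<1$, $n^\circ\ne0$.

\medskip
\emph{Step 3. The case $n=n^\circ=0$.} The output belongs to the equation for $F$. The terms $v\cdot\nabla\sigma^\circ$ and $v_2\vartheta^\circ$ have norm $\lesssim\varrho_m\|v\|_j\lesssim\lambda^{-2}$. By \eqref{s1}, the term $v^\circ\cdot\nabla\sigma$ has norm $\lesssim\e^{11/12}|m|\lambda^{-2}+\lambda^{-1}$, and $(V^\circ/y)\,y\partial_x\sigma$ has norm $\lesssim\e^{3/4}$.
\end{proof}

The expression $D\cQ_\e(h^\circ)h$ is symmetric in $h$ and $h^\circ$. Its norm is therefore at most $C\min\{\br j,\br{j^\circ}\}^N$. We now fix $s=N+16$. Then the quadratic maps $\cQ_\e$ are bounded on $X_\e$, uniformly in $\e$.

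\subsection{Continuation in $\e$}
Let $h^*$ be the solution of class $s+1$ from Proposition \ref{long}.

\begin{proposition}\label{cont}
Fix $\kappa$ sufficiently small. For all small $\e>0$, there is a solution $h^\e=\cQ_\e(h^\e)$ such that $1-D\cQ_\e(h^\e)$ is invertible on $X_\e$, and $\|h^\e-h^*\|_{X_\e}\to0$ as $\e\to0$.
\end{proposition}

\begin{proof}
Let $T_\e=D\cQ_\e(h^*)$, and let $\Pi_j$ be the projection onto the mode $j$.

\medskip
\emph{Step 1. High modes.} Fix $j^\circ$, and consider a sequence with $\e\to0$ and $|j|\to\infty$. If $|m|$ or $k$ stays bounded, then $\sqrt\e|m|/\lambda^2\le C\sqrt\e|m|^{1/3}\to0$, so $\Sigma\to0$. If both tend to infinity, the ratio of the norms $|\cdot|_{j+j^\circ}$ and $|\cdot|_j$ tends to $1$. We sum Lemma \ref{bilinear} over the modes of $h^*$ by dominated convergence. With \eqref{marginal} and Proposition \ref{long}(ii), this gives
$$
\limsup_{\e\to0,\ |j|\to\infty}\|T_\e\Pi_j\|\le C_0\kappa^{-1/2}\sum_{j^\circ}R^{|m^\circ|}|w^*_{1,j^\circ}(0)|\le C_0C_s\kappa^{1/18}.
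$$
Fix $\kappa$ so small that this is less than $1/2$. Since $X_\e$ is an $\ell^1$ sum over modes, there is $j_0$ such that, for small $\e$,
\begin{equation}\label{high}
\|T_\e h\|_{X_\e}\le\tfrac12\|h\|_{X_\e}+C\sum_{|j|\le j_0}[h]_j.
\end{equation}

\medskip
\emph{Step 2. Convergence of each mode.} Let $\e\to0$ along a sequence. Suppose that $h_\e$ is bounded in $X_\e$ and that each of its modes converges to that of $h$. We claim that each mode of $T_\e h_\e$ converges to that of $D\cQ_0(h^*)h$.

Since $s>N$, it suffices to consider one mode of $h_\e$ and one of $h^*$. By \eqref{Dinv}--\eqref{rec} and dominated convergence, the associated $w$ and $\sigma$ converge in $\cA^{\alpha+2}$ and $\cA^{\alpha+1}$, and $\hat\sigma$ converges locally uniformly. By \eqref{poisson}, $\hat v_2$ is then an approximate identity whose mass tends to $g_m$. So multiplication by $v_2$ converges strongly to multiplication by $g_m$ on $\cA^r$, for $0\le r\le\alpha+2$. The terms containing $v_1$, $\partial_yv_2=-\partial_xv_1$, $V$, or a positive power of $\e$ tend to zero by \eqref{crude}. This includes the equation for $\beta$, since $11/12>3/4$. The claim follows.

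In particular, $\cQ_\e(h^*)\to h^*$ mode by mode. Both are bounded in the norm with exponent $s+1$, and hence
\begin{equation}\label{residual}
\|\cQ_\e(h^*)-h^*\|_{X_\e}\to0.
\end{equation}

\medskip
\emph{Step 3. Uniform invertibility.} Suppose that $\|h_\e\|_{X_\e}=1$ and $\|h_\e-T_\e h_\e\|_{X_\e}\to0$ along a sequence $\e\to0$. We show that each mode of $h_\e$ is precompact. The Kolmogorov-Riesz criterion, applied in $\xi$, gives two facts.

(a) The product of a precompact set in $\cA^r$ and a bounded set in $\cA^{r'}$, $r'>r\geq0$, is precompact in $\cA^r$.

(b) By \eqref{crude}, each mode with $m\ne0$ of the fields $w$ and $\sigma$ associated with $h_\e$ is precompact in $\cA^r$, for $r<\alpha+2$ and $r<\alpha+1$ respectively.

The terms of $T_\e h_\e$ listed in Step 2 as tending to zero still do so. Fact (a) applies to every other term with a factor $w^*$, $\sigma^*$, or $\vartheta^*$, because that factor converges and the other one is bounded in a space of higher regularity. The remaining terms have the factor $v_2^*$. They are precompact by (a) and (b), unless the factor coming from $h_\e$ has $m=0$. In that case the output has $m\ne0$.

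Hence the modes of $h_\e$ with $m=0$ are precompact. Now (a) applies to the exceptional terms as well, so all modes are precompact. Along a subsequence they converge to those of some $h$ of class $16$. By Step 2, $h=D\cQ_0(h^*)h$, and by \eqref{high}, $h\ne0$. This contradicts Proposition \ref{long}(iii).

Thus $\|(1-T_\e)h\|_{X_\e}\ge c\|h\|_{X_\e}$ for small $\e$. For fixed $\e$, (a) and \eqref{crude} show that each $T_\e\Pi_j$ is compact; recall that $V^*=0$. By \eqref{high}, $1-T_\e$ is Fredholm of index zero. It is therefore invertible, uniformly in $\e$. The proposition follows from \eqref{residual} and the contraction principle.
\end{proof}

\subsection{Decay and nondegeneracy}
Let $\Pi$ be the projection onto the modes $j\neq0$. Let $\cH^r$ be the space of fields $\tilde u=\Pi\tilde u$ with the norm
$$
\sum_{j\ne0}R^{|m|}\big\|(|j|+|\xi|)^r\hat{\tilde u}_j\big\|_{L^2}.
$$
Define
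\begin{equation}\label{M}
\cM(\tilde u)=-\Pi(\tilde u\cdot\nabla\tilde u)-V\partial_x\tilde u-\tilde u_2V'e_1,\qquad \kappa V(y)=\int_0^yP_0\overline{\tilde u_1\tilde u_2}.
\end{equation}
If $\tilde u\in\cH^r$ with $r\ge1$, then $V\in L^\infty$ and $V'\in H^r$. Hence $\cM$ is a bounded polynomial map from $\cH^r$ to $\cH^{r-1}$.

\begin{theorem}\label{local}
There exist $\kappa,\e>0$ and $\tilde u^*\in\bigcap_r\cH^r$ such that

{\rm (i)} $\tilde u^*=\cG\cM(\tilde u^*)$, so that $u=\tilde u^*+Ve_1$ gives, through \eqref{scale}, a smooth steady solution of \eqref{NS} in $\R^3$;

{\rm (ii)} The mode $(1,0)$ of $\tilde u^*$ and the mode $(0,1)$ of $\tilde u_1^*$ are nonzero;

{\rm (iii)} The equation $\dot u=\cG D\cM(\tilde u^*)\dot u$ has no nonzero solution in $\cH^1$.
\end{theorem}

\begin{proof}
Fix a small $\e$ in Proposition \ref{cont}, and let $\tilde u=v+\sqrt\e\,w$ be associated with $h^\e$. The equation in (i) follows from \eqref{Q}, and (ii) from Proposition \ref{long}(i). We must prove decay in $y$.

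For $m\ne0$, \eqref{crude} and \eqref{poisson} bound $\hat{\tilde u}_j$ in $L^1\cap L^\infty$. Hence $P\tilde u$ and $\partial_x\tilde u$ belong to $\cH^0$. The field $\varphi=P_0\tilde u$ satisfies
$$
\varphi+\cG\Pi(\varphi\cdot\Xi)=-\cG\Pi P_0(P\tilde u\cdot\nabla P\tilde u),\qquad \Xi=\nabla(\varphi+Ve_1).
$$
We consider Fourier transforms, with values in $\ell^1_nL^l_\xi$. Those of $\varphi$ and $\Xi$ lie in $\ell^1L^1$, and that of the right-hand side lies in $\ell^1(L^1\cap L^2)$. Split $\Xi=\Xi_1+\Xi_2$, with $\hat\Xi_1\in\ell^1(L^1\cap L^2)$ and $\hat\Xi_2$ small in $\ell^1L^1$. Move the term with $\Xi_1$ to the right. By Lemma \ref{smooth}, the remaining operator is invertible on both spaces by the same Neumann series. Hence $\varphi\in\cH^0$.

It follows that $V$ is bounded and $\cM(\tilde u)\in\cH^0$. Lemma \ref{smooth} gives $\tilde u\in\cH^{3/2}$, and then $\tilde u\in\cH^r$ for all $r$ by iteration.

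By the same iteration, a solution $\dot u$ in (iii) lies in all $\cH^r$. Decompose it as in \eqref{total} and define $\dot h$ by the linearized right-hand sides of \eqref{Q}. Then $\dot h\in X_\e$ and $\dot h=D\cQ_\e(h^\e)\dot h$. So $\dot h=0$ and $\dot u=0$.
\end{proof}

\section{Steady Solutions in the Channel and Their Inviscid Limit}

We keep $\kappa$, $\e$, $R$, and $\tilde u^*$ from Theorem \ref{local}. Consider any sequence of parameters with
\begin{equation}\label{seq}
H_i\to\infty,\qquad (\e_i,\kappa_i)\to(\e,\kappa),\qquad \zeta_i\in[0,\infty].
\end{equation}
We pose \eqref{lin}, with the parameters $(\e_i,\kappa_i)$, on $I_i=(-H_i,H_i)$, subject to
\begin{equation}\label{bc}
u_2=0,\qquad u_l\pm\zeta_i\partial_yu_l=0\quad(l=1,3)\qquad\text{at } y=\pm H_i.
\end{equation}

\begin{lemma}\label{channel}
For large $i$ and every mode $j\ne0$, this problem has a unique solution $u=\cG_if$ for $f\in L^2(I_i)$, and
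\begin{equation}\label{res}
|j|^2\|u\|_{L^2(I_i)}+|j|\,\|\partial_yu\|_{L^2(I_i)}\le C\|f\|_{L^2(I_i)}.
\end{equation}
Fix $j$, and let $f^i\rightharpoonup f$ weakly in $L^2(\R)$. Then $\cG_if^i-\cG f$ tends to zero in $H^1_{\rm loc}$, and also in $L^2(I_i)$ if $m\ne0$. If $f^i\to f$ strongly, it tends to zero in $H^1(I_i)$.
\end{lemma}

\begin{proof}
Give the three components the weights $1,\e_i^2,\e_i^2$ in the $L^2$ inner product. The boundary terms have a good sign, so
\begin{equation}\label{energy}
\kappa_i\big(\|\partial_yu\|^2+K^2\|u\|^2\big)\le\operatorname{Re}\,(f-u_2e_1,u).
\end{equation}
On the whole line this holds with equality. If $m=0$, it also holds for $(u_2,u_3)$ alone, without the term $u_2e_1$. For large $|j|$, \eqref{energy} implies \eqref{res}.

Now fix $j$, and let $u^i$ be any solutions with data $f^i\rightharpoonup f$ that are bounded in $H^1(I_i)$. By interior regularity for \eqref{OS} and uniqueness on the line, $u^i\to\cG f$ in $H^1_{\rm loc}$.

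Suppose that $m\ne0$. Let $\chi$ be smooth, odd, and nondecreasing, with $\chi=1$ for $y\ge1$. Pair the two equations \eqref{OS} with $\chi u^i_2$ and $\chi\eta^i$, and take imaginary parts. The boundary terms are real by \eqref{bc}. By incompressibility, $u^i_2$ is bounded in $H^2(I_i)$. Hence the terms containing the data or derivatives of $\chi$ or $y\chi$ are bounded. We obtain
$$
\int_{I_i}y\chi\,\big(|\partial_yu^i_2|^2+|u^i_2|^2+|\eta^i|^2\big)\,dy\le C.
$$
With \eqref{rec}, this shows that $u^i-\cG f\to0$ in $L^2(I_i)$.

Let $f^i\to f$ strongly. If $m\ne0$, the right-hand side of \eqref{energy} converges to its value on the line. Together with weak convergence, this gives convergence in $H^1(I_i)$. If $m=0$, we apply this argument first to $(u_2,u_3)$ and then to $u$.

In particular, $f^i\to0$ is incompatible with $\|u^i\|_{H^1(I_i)}=1$. This proves \eqref{res} for the finitely many remaining modes. Existence follows from the Fredholm alternative.
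\end{proof}

We can now prove the main result, which is stated in the original variables.

\begin{theorem}\label{main}
Let $\ell_1,\ell_3>0$. There exist $\mu_0,c,C>0$ such that, for every $\mu\in(0,\mu_0)$ and every $\zeta\in[0,\infty]$, problem \eqref{NS}--\eqref{BC} has at least $c/\mu$ smooth steady solutions $u_\mu$, no two of which are translates of each other. Each of them satisfies
\begin{gather}
\|u_\mu-u_C\|_{L^\infty(\Omega)}\le C\mu^{1/2},\qquad c\mu^{1/4}\le\|\nabla(u_\mu-u_C)\|_{L^2(\Omega)}\le C\mu^{1/4},\label{m1}\\
\|\partial_zu_\mu\|_{L^\infty(\Omega)}\ge c,\qquad \|\partial_z^2u_\mu\|_{L^2(\Omega)}\ge c\mu^{-1/4}.\label{m2}
\end{gather}
\end{theorem}

\begin{proof}
\emph{Step 1. The fixed point problem.} Take a sequence \eqref{seq}. On $I_i$, define $\cM_i$ as in \eqref{M}, but with
$$
\kappa_iV(y)=\int_0^yP_0\overline{\tilde u_1\tilde u_2}-\frac y{H_i+\zeta_i}\int_0^{H_i}P_0\overline{\tilde u_1\tilde u_2}.
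$$
If $\tilde u$ satisfies \eqref{sym} and \eqref{bc}, the integrand is even and vanishes at the walls. Hence $Ve_1$ satisfies \eqref{bc} and the mean momentum balance. The norms $\|V\|_{W^{1,\infty}(I_i)}$ and $\|V'\|_{L^2(I_i)}$ are bounded in terms of the $H^1$ norm of $\tilde u$, uniformly in $i$.

For $f\in\cH^0$, let $\Phi_i(f)=\cM_i(\cG_if)$, extended by zero outside $I_i$. By \eqref{res} and the embedding $H^1\subset L^\infty$ in $y$, the $\Phi_i$ are uniformly bounded cubic polynomial maps on $\cH^0$. Let $f^*=\cM(\tilde u^*)$. By Lemma \ref{channel}, $\tilde u^i=\cG_if^*$ converges to $\tilde u^*$ in the $\cH^1$ norm over $I_i$. The associated $V_i$ are bounded and converge locally uniformly, and the $V_i'$ converge uniformly on $I_i$. Therefore
\begin{equation}\label{res2}
\Phi_i(f^*)\to f^*\qquad\text{in }\cH^0.
\end{equation}

\medskip
\emph{Step 2. Solvability.} Let $\dot f^i$ be bounded in $\cH^0$, and let each of its modes converge weakly to that of $\dot f$. We claim that
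\begin{equation}\label{compact}
D\Phi_i(f^*)\dot f^i\to D\cM(\tilde u^*)\cG\dot f\qquad\text{strongly in }\cH^0.
\end{equation}
By \eqref{res}, the modes of $\dot f^i$ with $|j|>j_0$ contribute $O(1/j_0)$. So we may consider a single mode of $\dot u^i=\cG_i\dot f^i$. It is bounded in $H^1(I_i)$ and converges in $H^1_{\rm loc}$. The variation of $V$ is bounded in $W^{1,\infty}(I_i)$ and converges locally in that norm.

Every term except $V_i\partial_x\dot u^i$ has a factor $\tilde u^i$, $\nabla\tilde u^i$, or $V_i'$. These factors have uniformly small tails, in $L^\infty\cap L^2$, $L^2$, and $L^\infty$ respectively, so these terms converge in $L^2$. The term $V_i\partial_x\dot u^i$ occurs only for $m\ne0$, and then $\dot u^i$ converges in $L^2(I_i)$. This proves \eqref{compact}.

If $\|\dot f^i\|_{\cH^0}=1$ and $(1-D\Phi_i(f^*))\dot f^i\to0$, then by \eqref{compact} a subsequence converges to some $\dot f=D\cM(\tilde u^*)\cG\dot f$ with $\dot f\neq0$. This contradicts Theorem \ref{local}(iii). Each $D\Phi_i(f^*)$ is compact, so $1-D\Phi_i(f^*)$ is uniformly invertible for large $i$.

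By \eqref{res2} and the contraction principle, $\Phi_i$ has a fixed point $f^i\to f^*$. The field $u=\cG_if^i+Ve_1$ is a bounded $H^1$ solution of the steady equations with \eqref{bc}. It is smooth by elliptic regularity for the Stokes system.

\medskip
\emph{Step 3. Return to the original variables.} The sequence \eqref{seq} was arbitrary. Hence there is $d>0$ such that a solution $u$ exists whenever $H>1/d$ and the parameters $(\e',\kappa')$ are within $d$ of $(\e,\kappa)$, for any slip length. After decreasing $d$, the norms $\|u\|_{L^\infty}$ and $\|\nabla u\|_{L^2}$ are uniformly bounded, and the two modes in Theorem \ref{local}(ii) are bounded below in $L^2$ on a fixed interval.

Given $\mu$ and positive integers $N_1,N_3$, set
$$
\delta=\frac{\ell_3}{2\pi N_3},\qquad \e'=\frac{2\pi N_1\delta}{\ell_1},\qquad \kappa'=\frac\mu{\e'\delta^2},\qquad H=\frac1\delta.
$$
Let $\delta_0=(\mu/(\e\kappa))^{1/2}$. These parameters lie in the above range if $\mu$ is small and $(N_1,N_3)$ is within a fixed small relative distance of $(\e\ell_1,\ell_3)/(2\pi\delta_0)$. There are at least $c/\mu$ such pairs.

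For each pair we use the slip length $\zeta/\delta$. Then \eqref{scale}, with $\e'$ in place of $\e$, defines a solution $u_\mu$ of \eqref{NS}--\eqref{BC} in $\Omega$. Since $\delta$ is comparable to $\mu^{1/2}$, the bounds on $u$ give \eqref{m1}--\eqref{m2}. The smallest positive frequencies of $u_\mu$ in $x$ and $z$ are $2\pi N_1/\ell_1$ and $2\pi N_3/\ell_3$. So different pairs give solutions that are not translates of each other.
\end{proof}

\begin{remark}
For $\zeta=0$, the energy identity shows that the mean shear stress on the walls equals $\mu+\mu|\Omega|^{-1}\|\nabla(u_\mu-u_C)\|_2^2$. It exceeds the laminar value $\mu$ by an amount comparable to $\mu^{3/2}$. Our construction does not give a drag that exceeds the laminar one by a fixed factor as $\mu\downarrow0$.
\end{remark}

\begin{remark}
Extending the solutions trivially in additional periodic variables gives Theorem \ref{main} in every dimension at least three. Under the vorticity condition \eqref{VBC} this range is sharp, by the planar argument in Section 1.
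\end{remark}

\begin{thebibliography}{99}
\bibitem{BGM} J. Bedrossian, P. Germain, and N. Masmoudi, On the stability threshold for the 3D Couette flow in Sobolev regularity, Ann. of Math. 185 (2017), 541--608.
\bibitem{COQ} G.-Q. Chen, D. Osborne, and Z. Qian, The Navier-Stokes equations with the kinematic and vorticity boundary conditions on non-flat boundaries, Acta Math. Sci. 29B (2009), 919--948.
\bibitem{CWZ} Q. Chen, D. Wei, and Z. Zhang, Transition threshold for the 3D Couette flow in a finite channel, Mem. Amer. Math. Soc. 296 (2024).
\bibitem{CWW} R. M. Chen, D. Wang, and W. Wang, Inviscid limit of steady Navier-Stokes equations with Navier friction boundary conditions in a periodic channel, arXiv:2611.31652.
\bibitem{CB} R. M. Clever and F. H. Busse, Three-dimensional convection in a horizontal fluid layer subjected to a constant shear, J. Fluid Mech. 234 (1992), 511--527.
\bibitem{Cr} A. D. D. Craik, Wave-induced longitudinal-vortex instability in shear flows, J. Fluid Mech. 125 (1982), 37--52.
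\bibitem{De} K. Deguchi, Self-sustained states at Kolmogorov microscale, J. Fluid Mech. 781 (2015), R6.
\bibitem{DHW} K. Deguchi, P. Hall, and A. Walton, The emergence of localized vortex-wave interaction states in plane Couette flow, J. Fluid Mech. 721 (2013), 58--85.
\bibitem{EZ} B. Eckhardt and S. Zammert, Small scale exact coherent structures at large Reynolds numbers in plane Couette flow, Nonlinearity 31 (2018), R66--R77.
\bibitem{GXX} C. Gui, C. Xie, and H. Xu, A selection principle for 2D steady Euler flows via the vanishing viscosity limit, arXiv:2601.08647.
\bibitem{HSh} P. Hall and S. Sherwin, Streamwise vortices in shear flows: harbingers of transition and the skeleton of coherent structures, J. Fluid Mech. 661 (2010), 178--205.
\bibitem{HS} P. Hall and F. T. Smith, On strongly nonlinear vortex/wave interactions in boundary-layer transition, J. Fluid Mech. 227 (1991), 641--666.
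\bibitem{Jo} D. D. Joseph, Nonlinear stability of the Boussinesq equations by the method of energy, Arch. Ration. Mech. Anal. 22 (1966), 163--184.
\bibitem{Ka} T. Kato, Remarks on zero viscosity limit for nonstationary Navier-Stokes flows with boundary, in: Seminar on Nonlinear Partial Differential Equations, Springer, 1984, 85--98.
\bibitem{LK} J. Lerner and E. Knobloch, The long-wave instability of a defect in a uniform parallel shear, J. Fluid Mech. 189 (1988), 117--134.
\bibitem{LMZ} H. Li, N. Masmoudi, and W. Zhao, A dynamical approach to the study of instability near Couette flow, Comm. Pure Appl. Math. 77 (2024).
\bibitem{LL} Y. C. Li and Z. Lin, A resolution of the Sommerfeld paradox, SIAM J. Math. Anal. 43 (2011), 1923--1954.
\bibitem{LZ} Z. Lin and C. Zeng, Inviscid dynamical structures near Couette flow, Arch. Ration. Mech. Anal. 200 (2011), 1075--1097.
\bibitem{MR} N. Masmoudi and F. Rousset, Uniform regularity for the Navier-Stokes equation with Navier boundary condition, Arch. Ration. Mech. Anal. 203 (2012), 529--575.
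\bibitem{Na} M. Nagata, Three-dimensional finite-amplitude solutions in plane Couette flow: bifurcation from infinity, J. Fluid Mech. 217 (1990), 519--527.
\bibitem{Nak} N. Nakamura, Two-dimensional mixing, edge formation, and permeability diagnosed in an area coordinate, J. Atmos. Sci. 53 (1996), 1524--1537.
\bibitem{Ro} V. A. Romanov, Stability of plane-parallel Couette flow, Funct. Anal. Appl. 7 (1973), 137--146.
\bibitem{Wa} F. Waleffe, On a self-sustaining process in shear flows, Phys. Fluids 9 (1997), 883--900.
\bibitem{XX} Y. Xiao and Z. Xin, On the vanishing viscosity limit for the 3D Navier-Stokes equations with a slip boundary condition, Comm. Pure Appl. Math. 60 (2007), 1027--1055.
\end{thebibliography}
\end{document}
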